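# Which classifiable C\*-algebras come from a single homeomorphism?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which classifiable C\*-algebras are crossed products $C(X)\rtimes\mathbb Z$. Besides the known obstruction in $K_1$ there is exactly one other, a splitting condition on $K_0$. We also find the least possible dimension of $X$, which is always at most two. Both obstructions disappear if a line bundle is allowed: every unital stably finite classifiable C\*-algebra is the C\*-algebra of a minimal homeomorphism, twisted by a line bundle, on a space of dimension at most two.

## 1. Introduction

Call a C\*-algebra *classifiable* if it is unital, simple, separable, nuclear, $\mathcal Z$-stable and satisfies the UCT. Such an algebra $A$ is determined by $K_0(A)$, the class $[1]$, $K_1(A)$, the trace simplex $\mathcal T(A)$, and the pairing $\rho_A:K_0(A)\to\operatorname{Aff}\mathcal T(A)$; see [CGSTW].

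### Previous results

Li [Li] gave every classifiable algebra a twisted groupoid model. Untwisted models for restricted invariants were found by Deeley–Putnam–Strung [DPS1, DPS2] and Haslehurst [Ha], among others. They are now known in general, by Ivanov–Raad [IR] and Evington–Sibbel [ES].

Much less is known about models given by group actions, which are the subject of [STW, Problem XLV]. Curda–Hua–Slutsky [CHS] recently realized the Jiang–Su algebra using an acyclic group. For the group $\mathbb Z$, crossed products of minimal homeomorphisms of infinite finite-dimensional compact metric spaces are classifiable [TW]. The range of their invariant is singled out as a fundamental remaining problem in [DPS2]. The main realization results are these.

- Cantor minimal systems give exactly the stably finite classifiable algebras with real rank zero, torsion-free $K_0$ and $K_1\cong\mathbb Z$ [HPS].
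- The groups $K_i=\mathbb Z^d\oplus F_i$, with $d\ge1$ and $F_i$ finite, occur with a unique trace that is integer-valued on $K_0$ [DPS2].
- For the extensions of Cantor systems constructed in [DPS3], the K-groups are computed, up to extension problems, in [Ha].

Homeomorphisms twisted by line bundles were studied in [AAF+], which asks whether such dynamical constructions can exhaust the invariant.

### New results

**Theorem A.** *A stably finite classifiable C\*-algebra $A$ is isomorphic to $C(X)\rtimes\mathbb Z$ for some homeomorphism of a compact Hausdorff space if and only if*

*(a) $K_1(A)$ has $\mathbb Z$ as a direct summand, and*

*(b) $K_0(A)=\Lambda\oplus S$, where $\Lambda$ is torsion-free, $[1]\in\Lambda$, and $\rho_A(S)=0$.*

*In that case the least possible covering dimension of $X$ is*

- *$2$ if $K_0(A)$ has torsion;*
- *$0$ if $K_0(A)$ is torsion-free, $K_1(A)\cong\mathbb Z$ and $A$ has real rank zero;*
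- *$1$ otherwise.*

For a Hermitian line bundle $V$ on $X$ and a homeomorphism $T$, let $B(X,V)$ be the Cuntz–Pimsner algebra of the module of sections $\Gamma(V)$ with left action $f\cdot\xi=\xi\,(f\circ T)$. For trivial $V$ this is $C(X)\rtimes\mathbb Z$.

**Theorem B.** *Every stably finite classifiable C\*-algebra is isomorphic to $B(X,V)$ for a minimal homeomorphism of a compact metrizable space $X$ with $\dim X\le2$ and a line bundle $V$ on $X$.*

So in the unital stably finite case, the groupoid in Li's theorem can always be the orbit relation of one homeomorphism. The construction also lowers the dimension of untwisted models. Li's unit spaces have dimension three when $K_1$ has torsion, and the one-dimensional models of [Ha] require $K_0$ to be a dimension group and $K_1$ to be torsion-free.

**Corollary C.** *Every stably finite classifiable C\*-algebra with torsion-free $K_0$ is the C\*-algebra of an untwisted principal étale groupoid whose unit space has dimension at most one.*

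Condition (b) is a real restriction. In both examples below, take a unique trace and $K_1=\mathbb Z$.

1. If $(K_0(A),[1])=(\mathbb Z\oplus\mathbb Z/2,(2,1))$, then $A$ is not a crossed product $C(X)\rtimes\mathbb Z$, although $M_2(A)$ is.
2. Let $K_0(A)$ be the subgroup of $\prod_p\mathbb Z/p$ consisting of the elements that are rational multiples of $[1]=(1,1,\dots)$ modulo torsion. Its quotient by torsion is $\mathbb Q$, but it contains no copy of $\mathbb Q$. So $A$ is not even stably isomorphic to such a crossed product.

All three results rest on a dynamical realization theorem. Its notation is defined in Section 2: $h^k(X)$ is the cohomology of the mapping torus, and $\mathcal M(X)$ is the simplex of invariant measures.

**Theorem D.** *Let $\Delta$ be a nonempty metrizable Choquet simplex and $\Lambda$ a countable torsion-free abelian group. Let $u\in\Lambda$, and let $\rho:\Lambda\to\operatorname{Aff}\Delta$ be a homomorphism with $\rho(u)=1$. Let $G$ and $S$ be countable abelian groups. Then there is a minimal system $X$ with $\dim X\le2$ and*
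$$(\mathcal M(X),h^1(X),u_X,\rho_X)\cong(\Delta,\Lambda,u,\rho),\qquad h^2(X)\cong G,\qquad h^3(X)\cong S .$$
*Moreover $H^2(X)^{\mathbb Z}=0$, and $\dim X\le1$ if $S=0$.*

We first prescribe the simplex. Extensions by circles and solenoids then create classes in $h^1$ and kill classes in $h^2$. After each such extension, blow-ups of orbits bring the dimension back to one. The blow-ups descend from constructions of Denjoy and Floyd and from those in [DPS3, Ha].

## 2. Preliminaries

Spaces are separable and metrizable. We write $H^*$ for integral Čech cohomology. On compact spaces it is countable and turns inverse limits into direct limits.

A *minimal system* is an infinite compact space $X$ with a minimal homeomorphism, usually denoted $T$. It has no isolated or periodic points. Its mapping torus $M_X=X\times[0,1]/(x,1)\sim(Tx,0)$ is connected. Put $h^k(X)=H^k(M_X)$. The Wang sequence is
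$$0\to H^{k-1}(X)_{\mathbb Z}\xrightarrow{\ j\ }h^k(X)\to H^k(X)^{\mathbb Z}\to0, \tag{1}$$
where the subscript denotes coinvariants and the superscript invariants.

The group $h^1(X)=[M_X,\mathbb T]$ is torsion-free. It contains the class $u_X$ of $[x,t]\mapsto e^{2\pi it}$. For $f:M_X\to\mathbb T$, let $2\pi w_f(x)$ be the increment of $\arg f$ along $\{x\}\times[0,1]$. Schwartzman's asymptotic cycle is the homomorphism
$$\rho_X:h^1(X)\to\operatorname{Aff}\mathcal M(X),\qquad \rho_X([f])(\mu)=\int w_f\,d\mu .$$

An extension $\pi:Y\to X$ is *tight* if $Y$ is minimal and $\pi_*:\mathcal M(Y)\to\mathcal M(X)$ is bijective. It is *neutral* if, in addition, it induces isomorphisms on $h^1$ and on the torsion subgroup $\operatorname{Tor}h^2$. Both properties pass to compositions and to inverse limits of sequences. A tight extension inducing an isomorphism on $h^1$ preserves $(\mathcal M,h^1,u,\rho)$.

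A map to a pointed space is *supported in* an open set $U$ if it equals the base point off a compact subset of $U$. We use the following standard facts about a compact space $K$; see [HW].

- $\dim K<d$ if and only if the nowhere zero maps are dense in $C(K,\mathbb R^d)$.
- Countable closed unions and inverse limits do not raise dimension.
- If $\dim K\le d$, then $K$ has a countable base whose boundaries have dimension less than $d$.
- (Hopf) If $\dim K\le d$, $d\ge1$ and $U\subset K$ is open, then every class in $H^d_c(U)$ is represented by a map $K\to S^d$ supported in $U$.

For a minimal system $X$, the tracial states of $B(X,V)$ correspond to the invariant measures by $\tau_\mu=\mu\circ E$, where $E$ is the canonical expectation. If $\dim X<\infty$, then $B(X,V)$ is classifiable. For both facts see [AAF+, Sections 4 and 5].

## 3. K-theory and the obstruction

This section adapts the methods of Paschke [Pa] and Exel [Ex] to line bundles. Let $X$ be a minimal system and $B=B(X,V)$. Put $\theta_i=1-[V]T^*$ on $K^i(X)$. Pimsner's sequence [Pi] gives
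$$0\to\operatorname{coker}\theta_i\to K_i(B)\to\ker\theta_{1-i}\to0 . \tag{2}$$

The algebra $\mathfrak L=\Gamma(\operatorname{End}(\mathbb C\oplus V))$ has the K-theory of $X$. It embeds in $M_2(B)$ by
$$\iota\begin{pmatrix}f&\eta^*\\ \xi&g\end{pmatrix}=\begin{pmatrix}f&\eta^*\\ \xi&g\circ T^{-1}\end{pmatrix}.$$
Let $\mathcal A$ consist of those $F\in C([0,1],\mathfrak L)$ such that $F(0)=\operatorname{diag}(f,0)$ and $F(1)=\operatorname{diag}(0,f\circ T)$ for some $f\in C(X)$. The ideal $C_0((0,1),\mathfrak L)$ gives an exact sequence
$$0\to\operatorname{coker}\theta_0\to K_1(\mathcal A)\to\ker\theta_1\to0. \tag{3}$$

Let $r_t\in M_2(\mathbb C)$ be rotation by $\pi t/2$. For a unitary $F\in1+M_n(\mathcal A)$, the path $G(t)=r_t^*\iota(F(t))r_t$ is closed. Let $\Phi[F]\in K_0(B)=\pi_1(U_\infty(B))$ be the class of $t\mapsto G(t)G(0)^*$.

**Lemma 3.1.** *$\Phi:K_1(\mathcal A)\to K_0(B)$ is an isomorphism.*

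*Proof.* We compare (3) with (2). By Bott periodicity, $\Phi$ is the identity on $\operatorname{coker}\theta_0$.

Let $e$ be the vacuum projection in the Toeplitz algebra. Lift $\iota$ to a \*-homomorphism into $2\times2$ matrices over the Toeplitz algebra, using creation operators off the diagonal and $(g\circ T^{-1})(1-e)$ in the last entry. If $F(0)=\operatorname{diag}(v,1)$, this lifts $G$ to a unitary path from $\operatorname{diag}(v,1)$ to $\operatorname{diag}(v(1-e)+e,1)$. So the boundary of $\Phi[F]$ is $\pm[ve+1-e]$, which is $\pm[v]\in\ker\theta_1$, with a universal sign. Apply the five lemma. ∎

The pointwise determinant of $F$ is a map $M_X\to\mathbb T$. Define
$$D=\det\circ\,\Phi^{-1}:K_0(B)\to h^1(X).$$
Take $F$ smooth in $t$. The terms containing $r_t'$ cancel under the trace, so
$$\tau_\mu(\Phi[F])=\frac1{2\pi i}\int_0^1(\tau_\mu\otimes\operatorname{Tr})(G'G^*)\,dt=\frac1{2\pi i}\int_0^1\!\!\int_X\operatorname{Tr}(F'F^*)\,d\mu\,dt .$$
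Since $\operatorname{Tr}(F'F^*)=(\det F)'/\det F$, we obtain
$$\tau_\mu(g)=\rho_X(Dg)(\mu)\qquad(g\in K_0(B)). \tag{4}$$

**Lifting classes.** Put $J=[\frac13,\frac23]$. Suppose $Z\subset X$ is closed and $s$ is a unit section of $V$ over $X\setminus Z$. Choose a continuous function $\alpha$ equal to $0$ on $[0,\frac13]$ and to $\pi/2$ on $[\frac23,1]$. Let $P(x,t)$ be the projection onto the vector $(\cos\alpha(t),\sin\alpha(t)\,s(x))$. It extends continuously to the complement of $Z\times J$. Hence
$$\Psi:H^1(M_X,Z\times J)\to K_0(B),\qquad \Psi[f]=\Phi[1+(f-1)P], \tag{5}$$
is a well-defined homomorphism, where $f:M_X\to\mathbb T$ equals $1$ on $Z\times J$.

The composition $D\Psi$ is the natural map to $h^1(X)$. The class $\tilde u$ of $\exp(2\pi i\min(3t,1))$ lifts $u_X$. Its unitary in (5) is the Bott loop of $\operatorname{diag}(1,0)$, so $\Psi(\tilde u)=[1]$.

**Proposition 3.2.** *For every minimal system $X$, of any dimension, $C(X)\rtimes\mathbb Z$ satisfies (a) and (b).*

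*Proof.* Here $V$ is trivial. By minimality, elements of $\ker\theta_0$ have constant rank, and $[1]\in\ker\theta_0$. So (2) gives a surjection $K_1(B)\to\mathbb Z$, proving (a).

Taking $Z=\varnothing$ in (5) gives
$$K_0(B)=\Psi(h^1(X))\oplus\ker D,\qquad [1]=\Psi(u_X). \tag{6}$$
The first summand is torsion-free, and all traces vanish on the second by (4). ∎

**Proposition 3.3.** *Suppose $\dim X\le2$ and $H^2(X)^{\mathbb Z}=0$. Put $c=j(c_1(V))\in h^3(X)$. There is an exact sequence*
$$0\to h^3(X)/\mathbb Zc\to K_0(B)\xrightarrow{D}h^1(X)\to0 .$$
*Its first map sends $j(d)$ to the image of the element of $K^0(X)$ with rank $0$ and first Chern class $d$. Moreover $K_1(B)\cong\mathbb Z\oplus h^2(X)$ if $c=0$, and $K_1(B)\cong h^2(X)$ if $c$ has infinite order.*

*Proof.* In dimension at most two, $K^0=H^0\oplus H^2$ via rank and $c_1$, and $K^1=H^1$ via the determinant. Then $\theta_1=1-T^*$ and
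$$\theta_0(r,d)=\big((1-T^*)r,\ (1-T^*)d-(T^*r)\,c_1(V)\big).$$
By (1), $h^2(X)=H^1(X)_{\mathbb Z}$ and $h^3(X)=H^2(X)_{\mathbb Z}$. The snake lemma gives $\ker\theta_0\cong\{m\in\mathbb Z:mc=0\}$ and
$$0\to h^3(X)/\mathbb Zc\to\operatorname{coker}\theta_0\to H^0(X)_{\mathbb Z}\to0 .$$
The determinant maps (3) to (1) with $k=1$, by the rank on the left and an isomorphism on the right. This proves the statement about $K_0$. The statement about $K_1$ follows from (2). ∎

## 4. Prescribing the simplex

The next construction is a dynamical version of Thomsen's realization of trace simplices by interval algebras [Th].

**Proposition 4.1.** *Let $(X_0,T_0)$ be a uniquely ergodic minimal system and $\Delta$ a nonempty metrizable Choquet simplex. There is a minimal extension $X\to X_0$ with $\mathcal M(X)\cong\Delta$ and $\dim X\le\dim X_0+1$ that induces isomorphisms on $h^*$.*

*Proof.* Let $\mu$ be the invariant measure. Put $I=[0,1]$, $P=X_0\times I$ and $R=T_0\times\mathrm{id}$. The $R$-invariant probability measures are the products $\mu\times m$.

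**Step 1.** *Let $t\mapsto m_t$ be a continuous path of fully supported probability measures on $I$. There are maps $\psi^{(N)}:P\to P$ over $X_0$ that commute with $R^{\pm1}$ up to an error tending uniformly to $0$, and such that $\psi^{(N)}_*(\mu\times m)\to\mu\times\int m_t\,dm(t)$ uniformly in $m$.*

By Rokhlin's lemma, choose a compact set whose first $N$ iterates are disjoint and have total measure greater than $1-1/N$. Let $\eta:X_0\to I$ equal $1$ on it and be supported in an open set $U$ whose first $N$ iterates are disjoint. Put
$$\varphi_N(T_0^ix)=\eta(x)\,(1-|1-2i/N|)\qquad(x\in U,\ 0\le i<N),$$
and $\varphi_N=0$ elsewhere. Then $\|\varphi_N\circ T_0-\varphi_N\|\le2/N$, and $(\varphi_N)_*\mu$ tends to Lebesgue measure. Every limit point of $(\mathrm{id},\varphi_N)_*\mu$ is $R$-invariant, so these measures tend to $\mu\times\mathrm{Leb}$.

The quantile function $k(s,t)=\min\{y:m_t[0,y]\ge s\}$ is jointly continuous, because each $m_t$ has full support. The maps $\psi^{(N)}(x,t)=(x,k(\varphi_N(x),t))$ have the required properties.

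**Step 2: the inverse system.** By [LL], $\Delta=\varprojlim(\Delta_n,p_n)$, with finite-dimensional simplices $\Delta_n$ and affine surjections $p_n:\Delta_{n+1}\to\Delta_n$. Fix paths $b_n:I\to\Delta_n$ through all the vertices. For $\nu\in\operatorname{Prob}(P)$ put $\beta_n(\nu)=\int b_n(t)\,d\nu(x,t)$. Set $\varepsilon_0=1$. For $n=1,2,\dots$ make the following choices in order, omitting conditions on maps with index $0$.

1. Choose a norm $\|\cdot\|_n$ on the ambient space of $\Delta_n$ so large that $p_{n-1}$ is $1$-Lipschitz into $\|\cdot\|_{n-1}$, and $\sigma_{n-1}p_{n-1}$ is $1$-Lipschitz into $W_{n-1}$.
2. Choose an affine map $\sigma_n$ from $\Delta_n$ to the fully supported $R$-invariant measures with $\|\beta_n\sigma_nv-v\|_n\le\varepsilon_{n-1}$. At a vertex, use on $I$ a point mass mixed with a little Lebesgue measure.
3. Choose a compatible metric $d_n$ on $P$ for which $(x,t)\mapsto b_n(t)$ and $\psi_{n-1}:(P,d_n)\to(P,d_{n-1})$ are $1$-Lipschitz. Let $W_n$ be its Kantorovich metric on $\operatorname{Prob}(P)$. Then $\beta_n$ and $(\psi_{n-1})_*$ are $1$-Lipschitz.
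4. By compactness, choose $0<\varepsilon_n\le\varepsilon_{n-1}/2$ such that the following hold, with distances between measures taken in $W_n$.
   - (i) If $d_n(x,y)\le2\varepsilon_n$, then $d_n(R^{\pm1}x,R^{\pm1}y)\le1/n$.
   - (ii) If $W_n(R_*\nu,\nu)\le2\varepsilon_n$, then $\nu$ is within $\varepsilon_{n-1}$ of an $R$-invariant measure.
   - (iii) If $\nu$ is within $4\varepsilon_n$ of $\sigma_n(\Delta_n)$, then $W_n(R_*\nu,\nu)\le1/n$, and $\nu$ charges every open $d_n$-ball of radius $1/n$.
5. By Step 1, choose $\psi_n:P\to P$ over $X_0$ such that, for all $x\in P$ and all $R$-invariant $\nu$,
$$d_n(\psi_nR^{\pm1}x,R^{\pm1}\psi_nx)\le\varepsilon_n,\qquad W_n\big((\psi_n)_*\nu,\ \sigma_np_n\beta_{n+1}\nu\big)\le\varepsilon_n .$$

Let $X=\varprojlim(P,\psi_n)$ and $\psi_{n,m}=\psi_n\cdots\psi_{m-1}$. The limits
$$(T^\pm x)_n=\lim_m\psi_{n,m}R^{\pm1}x_m$$
are uniform, and $d_n((T^\pm x)_n,R^{\pm1}x_n)\le2\varepsilon_n$.

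For two points of $X$, two measures on $X$, or two points of $\Delta$, the distance between the $n$th coordinates is nondecreasing in $n$. So the two are equal if that distance tends to $0$. With (i), this shows that $T=T^+$ and $T^-$ are mutually inverse.

Clearly $T$ covers $T_0$ and $\dim X\le\dim X_0+1$. Each $\psi_n$ is homotopic to the identity over $X_0$. So $X\to X_0$ is an isomorphism on $H^*$, and by (1) on $h^*$.

**Step 3: the measures.** For $\tau=(\tau_n)\in\Delta$, choices 1, 2 and 5 give
$$W_m\big((\psi_m)_*\sigma_{m+1}\tau_{m+1},\ \sigma_m\tau_m\big)\le2\varepsilon_m .$$
Hence $\Sigma(\tau)_n=\lim_m(\psi_{n,m})_*\sigma_m\tau_m$ defines a continuous affine map $\Sigma:\Delta\to\operatorname{Prob}(X)$, and $W_n(\Sigma(\tau)_n,\sigma_n\tau_n)\le4\varepsilon_n$.

By (iii), the $n$th coordinates of $T_*\Sigma(\tau)$ and $\Sigma(\tau)$ are within $2\varepsilon_n+1/n$. So $\Sigma(\tau)$ is invariant. Since $\|\beta_n\Sigma(\tau)_n-\tau_n\|_n\le4\varepsilon_n+\varepsilon_{n-1}$, the map $\Sigma$ is injective.

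Let $\nu\in\mathcal M(X)$. By (ii), $\nu_{n+1}$ is within $\varepsilon_n$ of an $R$-invariant measure. By choice 5, $\nu_n$ is within $2\varepsilon_n$ of $\sigma_n(\Delta_n)$, hence within $6\varepsilon_n$ of $\Sigma(\tau)_n$ for some $\tau$. Since $n$ is arbitrary and $\Sigma(\Delta)$ is closed, $\nu\in\Sigma(\Delta)$.

Finally, (iii) shows that every invariant measure has full support. So $T$ is minimal. ∎

## 5. Blowing up orbits

A closed set $Z\subset X$ is *wandering* if $Z\cap T^nZ=\varnothing$ for all $n\ne0$. Such a set is null for every invariant measure. In a minimal system it is therefore nowhere dense.

**Lemma 5.1.** *Let $X$ be minimal with $\dim X\le d$, where $d\ge1$. For a dense set of $f\in C(X,\mathbb R^d)$, the set $f^{-1}(0)$ is wandering and has dimension at most $0$.*

*Proof.* Take a countable base whose boundaries have dimension less than $d$. For each boundary, having no zero on it is an open dense condition on $f$.

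For each $n\ne0$, cover $X$ by finitely many compact sets $K$ with $K\cap T^nK=\varnothing$. The restrictions of $f$ to $K$ and $T^nK$ can be perturbed independently, and $\dim K<2d$. So it is an open dense condition that $(f,f\circ T^n)$ have no zero on $K$. Apply Baire's theorem. ∎

For a surjection $q:\hat X\to X$ of compact spaces, write $H^*(q)$ for the cohomology of its mapping cylinder relative to $\hat X$. There is a long exact sequence
$$\cdots\to H^k(q)\to H^k(X)\to H^k(\hat X)\to H^{k+1}(q)\to\cdots .$$
If $q$ is injective over $X\setminus Z$, with $Z$ closed, then restriction gives $H^*(q)\cong H^*(q^{-1}Z\to Z)$. Indeed, the part discarded is $(X\setminus Z)\times(0,1]$, whose compactly supported cohomology vanishes.

**Lemma 5.2.** *Let $X$ be minimal and $Z$ wandering. Let $q:\hat X\to X$ be a surjection of compact spaces, injective over $X\setminus Z$, with $q^{-1}(X\setminus Z)$ dense. Equip*
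$$Y=\{(y_n)\in\hat X^{\mathbb Z}:q(y_{n+1})=Tq(y_n)\}$$
*with the shift, and put $\pi=q\circ\mathrm{pr}_0$. Then:*

1. *$\pi$ is tight, and $\dim Y\le\max(\dim X,\dim q^{-1}Z)$.*
2. *$H^k(\pi)\cong\bigoplus_{\mathbb Z}H^k(q)$, with $T^*$ acting as the shift.*
3. *The maps $j$ and $j\circ\mathrm{pr}_0^*$ carry the long exact sequence of $q$, up to signs, to a long exact sequence*
$$\cdots\to H^k(q)\to h^{k+1}(X)\to h^{k+1}(Y)\to H^{k+1}(q)\to\cdots,$$
*acting identically on the terms $H^*(q)$.*

*Proof.* The set $X^\circ=X\setminus\bigcup_nT^nZ$ has full measure for every invariant measure, and $\pi$ is injective over it. So $\pi_*$ is bijective.

We show that $\pi^{-1}(X^\circ)$ is dense. Let $y\in Y$ with $q(y_n)\in Z$. The set $q^{-1}(X^\circ)$ is dense in $\hat X$, so there are $y^{(i)}\in\pi^{-1}(X^\circ)$ with $y^{(i)}_n\to y_n$. All other coordinates also converge, because $q^{-1}$ is continuous on $X\setminus Z$.

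A nonempty closed invariant subset of $Y$ maps onto $X$. It therefore contains $\pi^{-1}(X^\circ)$ and equals $Y$. Thus $\pi$ is tight.

Write $Y=\varprojlim Y_N$, where $Y_N$ retains the coordinates $|n|\le N$. The map $Y_N\to X$ is a copy of $q^{-1}Z\to Z$ over each of the disjoint sets $T^{-n}Z$, $|n|\le N$, and is injective elsewhere. This gives the dimension bound. It also shows that the maps $\mathrm{pr}_n^*$ identify $H^k(Y_N\to X)$ with $\bigoplus_{|n|\le N}H^k(q)$, which proves assertion 2.

On $\bigoplus_{\mathbb Z}H^k(q)$, the map $1-T^*$ is injective with cokernel $H^k(q)$. By the relative Wang sequence, $j\circ\mathrm{pr}_0^*:H^k(q)\to H^{k+1}(M_Y\to M_X)$ is an isomorphism. Assertion 3 follows by naturality. ∎

**Proposition 5.3.** *Every finite-dimensional minimal system has a neutral extension of dimension at most one.*

*Proof.* Suppose $\dim X\le d$ with $d\ge2$. It suffices to lower the bound to $d-1$. We first prove the following claim.

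*Given $f\in C(X,\mathbb R^d)$ and $\varepsilon>0$, there is a neutral extension of dimension at most $d$ on which $f$ is within $3\varepsilon$ of a nowhere zero map.*

After a perturbation of size less than $\varepsilon$, the set $Z=f^{-1}(0)$ is as in Lemma 5.1. We may assume it is nonempty. Choose distinct points $x_i\notin Z$ with $|f(x_i)|<\varepsilon$, and vectors $v_i\in S^{d-1}$, such that the cluster set of $(x_i,v_i)$ is $Z\times S^{d-1}$.

The set $\{x_i\}$ is closed and discrete in $X\setminus Z$. By Tietze's theorem there is a continuous $w:X\setminus Z\to\mathfrak{so}(d)$, vanishing where $|f|\ge\varepsilon$, such that $g=\exp(w)f/|f|$ satisfies $g(x_i)=v_i$. The closure of the graph of $g$ is
$$\hat X=\operatorname{graph}(g)\cup(Z\times S^{d-1}).$$
On $\hat X$, the map $(x,v)\mapsto\max(|f(x)|,\varepsilon)\,v$ is nowhere zero and within $2\varepsilon$ of $f$.

Apply Lemma 5.2. Here $H^k(q)=H^{k-d}(Z)$, which vanishes for $k\le1$ and is torsion-free for $k=2$. So the extension is neutral, and the claim holds.

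Apply the claim successively to a countable dense set of maps in $C(X,\mathbb R^d)$ and all $\varepsilon=1/n$, and let $X'$ be the inverse limit. Every map in $C(X,\mathbb R^d)$ is then a limit of nowhere zero maps on $X'$. Repeat to obtain $X\leftarrow X'\leftarrow X''\leftarrow\cdots$. On the inverse limit the nowhere zero maps are dense, so its dimension is less than $d$. ∎

Next we insert a continuum along one orbit, with control of the resulting extension of cohomology groups. The data are:

- a minimal system $X$ and a point $x_0$;
- disjoint nonempty open sets $U_n$ converging to $x_0$, with $x_0\notin\overline{U_n}$;
- a continuum $C=\varprojlim(R_n,p_n)$, where the $R_n$ are pointed connected finite complexes and the $p_n$ are based maps;
- maps $f_n:X\to R_n$ supported in $U_n$.

Every continuum has such a presentation. Write $p_{k,n}:R_n\to R_k$ for the composite maps. We require
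$$\operatorname{dist}\big(c_k,\ p_{k,n}f_n(X)\big)\xrightarrow[n\to\infty]{}0\qquad\text{for all }(c_k)\in C\text{ and all }k. \tag{7}$$
This can always be arranged by homotopies supported in $U_n$. Make $f_n$ constant on a small open set. In disjoint open subsets of that set, let it run along paths to finitely many prescribed points.

Define $g_k:X\setminus\{x_0\}\to R_k$ to be $p_{k,n}f_n$ on $U_n$ for $n\ge k$, and the base point elsewhere. Then $g_k=p_kg_{k+1}$ off $U_k$. Together with (7), this shows that the closure $\hat X$ of the graph of $(g_k)_k$ has fibre exactly $C$ over $x_0$. Each $g_k$ extends to $\hat X$. Let $\pi:Y\to X$ be given by Lemma 5.2.

**Lemma 5.4.** *The extension $\pi$ is tight, and $\dim Y\le\max(\dim X,\dim C)$. For $k\ge0$ there are exact sequences*
$$0\to h^{k+1}(X)\to h^{k+1}(Y)\to\tilde H^k(C)\to0 .$$
*The maps $s_n=j\,\mathrm{pr}_0^*g_n^*:\tilde H^k(R_n)\to h^{k+1}(Y)$ lift the natural maps to $\tilde H^k(C)$, and*
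$$s_n=s_{n+1}p_n^*+\pi^*jf_n^*. \tag{8}$$
*If $H^1(C)=0$ and $H^2(X)^{\mathbb Z}=0$, then $H^2(Y)^{\mathbb Z}=0$.*

*Proof.* We have $H^{k+1}(q)=\tilde H^k(C)$. The restriction $H^k(\hat X)\to\tilde H^k(C)$ is onto, since every class comes from some $R_n$. Lemma 5.2(3) now gives the exact sequences and the lifts.

The map $g_n$ is the union of $p_ng_{n+1}$ and $f_nq$, which have disjoint supports. It therefore factors through the fold map $R_n\vee R_n\to R_n$, which gives (8).

If $H^1(C)=0$, Lemma 5.2(2) gives an equivariant exact sequence $0\to H^2(X)\to H^2(Y)\to\bigoplus_{\mathbb Z}H^2(C)$. The last statement follows. ∎

## 6. Circle and solenoid extensions

The next lemma uses the generic-cocycle method of Glasner–Weiss [GW]. We need it for all invariant measures at once. Let $\mathcal N$ be the closure in $C(X,\mathbb R)$ of the coboundaries $\partial b=b\circ T-b$.

**Lemma 6.1.** *Let $X$ be minimal with $\dim X\le1$. Let $\pi:E\to X$ be a principal $\mathbb T$-bundle and $T_E$ a bundle automorphism covering $T$. Put $T_a(e)=e^{2\pi ia(\pi e)}T_E(e)$. For a residual set of $a\in\mathcal N$, the extension $(E,T_a)\to X$ is tight.*

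*Proof.* It suffices that all $T_a$-invariant measures be $\mathbb T$-invariant. Such measures are determined by their projections and have full support.

For $l\ge1$, let $C_l$ be the space of $F\in C(E)$ with $F(ze)=z^lF(e)$. A probability measure is $\mathbb T$-invariant if it annihilates every $C_l$. For $F\in C_l$ with $\|F\|\le1$ and $\varepsilon>0$, the set
$$\{a\in\mathcal N:|\nu(F)|<5\varepsilon\text{ for all }T_a\text{-invariant }\nu\}$$
is open. By Baire's theorem we need only show that it is dense.

Multiplication by $e^{2\pi ib}$ conjugates $T_E$ to $T_{\partial b}$, and pulls $F$ back to $e^{2\pi ilb}F\in C_l$. So it is enough to prove the following claim for all such $F$.

*For every $\delta>0$ there is $b\in C(X,\mathbb R)$ with $\|\partial b\|\le\delta$ and $|\nu(e^{2\pi ilb}F)|\le4\varepsilon$ for all $T_E$-invariant $\nu$.*

Assume $\varepsilon<1$. Fix integers $R>\varepsilon^{-2}$ and $N\ge\max(R,R/(l\delta\varepsilon))$. For $n\ge N$ and $1\le r\le R$, the formula
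$$Q_{n,r}(\pi e)=\Big|\sum_{m=0}^{n-1}e^{2\pi irm/n}F(T_E^me)\Big|$$
defines a continuous function on $X$. Bessel's inequality gives $\sum_rQ_{n,r}^2\le n^2$. So at each point some $r$ satisfies $Q_{n,r}<\varepsilon n$.

The sets whose boundary is null for all invariant measures form a $T$-invariant algebra. It contains a base, by Lemma 5.1 with $d=1$. In this algebra choose a nonempty open set whose return times are all at least $N$. Partition it into finitely many pieces from the algebra such that the $k$th piece has constant return time $n_k$ and satisfies $Q_{n_k,r_k}<\varepsilon n_k$ for some $r_k$.

Let $O_k$ be the interior of the $k$th piece. The open sets $T^mO_k$, $0\le m<n_k$, are disjoint, and their union has full measure for every $\mu\in\mathcal M(X)$. By compactness of $\mathcal M(X)$, there are compact $K_k\subset O_k$ with $\sum_kn_k\mu(K_k)>1-\varepsilon$ for all $\mu$. Take $\eta_k:X\to[0,1]$ supported in $O_k$ and equal to $1$ on $K_k$. Put
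$$b(T^mx)=\eta_k(x)\min\Big(\frac{r_km}{ln_k},\ \delta(n_k-m)\Big)\qquad(x\in O_k,\ 0\le m<n_k),$$
and $b=0$ elsewhere.

The minimum vanishes at $m=0$ and $m=n_k$, and its increments are at most $\delta$. So $\|\partial b\|\le\delta$. The minimum equals its first term for all but at most $R/(l\delta)\le\varepsilon n_k$ values of $m<n_k$. By invariance, with $\mu=\pi_*\nu$,
$$|\nu(e^{2\pi ilb}F)|\le\sum_k\mu(K_k)(\varepsilon n_k+2\varepsilon n_k)+\varepsilon\le4\varepsilon .$$
This proves the claim. ∎

**Lemma 6.2.** *Let $X$ be minimal with $\dim X\le1$. Let $P_k$ be principal $\mathbb T$-bundles over $M_X$. Let $\kappa_k:P_{k+1}\to P_k$ be maps over $M_X$ with $\kappa_k(zp)=z^{d_k}\kappa_k(p)$, where $d_k\ge1$. Then there is a tight extension $E\to X$ with $\dim E\le2$ and $M_E\cong\varprojlim P_k$ over $M_X$.*

*If $P_1=M_X\times\mathbb T$, the value of $\rho_E$ on the coordinate $P_1\to\mathbb T$ can be any prescribed $\gamma\in\operatorname{Aff}\mathcal M(X)$.*

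*Proof.* Put $E_k=P_k|_X$. The pullback of $P_1$ to $X\times[0,1]$ is isomorphic to $E_1\times[0,1]$. So $P_1$ is the mapping torus of a bundle automorphism of $E_1$.

In the product case we choose this identification as follows. Write $\gamma(\mu)=\int a_0\,d\mu$ with $a_0$ continuous. This is possible because $C(X,\mathbb R)/\mathcal N\to\operatorname{Aff}\mathcal M(X)$ has dense range and is isometric, as Birkhoff averages show. Use the automorphism $(x,z)\mapsto(Tx,e^{2\pi ia_0(x)}z)$ and the identification $[x,z,t]\mapsto([x,t],e^{2\pi ita_0(x)}z)$.

The suspension flow on $P_1$ lifts uniquely through the finite coverings $\kappa_k$. By uniqueness, the lifts commute with $\mathbb T$. This presents the $P_k$ as mapping tori of compatible automorphisms of the $E_k$.

Perturb the $k$th automorphism by $a/(d_1\cdots d_{k-1})$, as in Lemma 6.1. For generic $a\in\mathcal N$, every $E_k\to X$ becomes tight. Hence $E=\varprojlim E_k$ is tight over $X$, and $\dim E\le2$. The maps
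$$[e,t]\mapsto\big[\exp\big(2\pi it\,a(\pi e)/(d_1\cdots d_{k-1})\big)e,\ t\big]$$
identify the new mapping tori compatibly with the old ones. In the product case the coordinate has winding function $a_0+a$, and $a$ has integral $0$ for every invariant measure. ∎

**Proposition 6.3.** *Let $X$ be minimal with $\dim X\le1$. In each of the following situations there is a tight extension $E\to X$ with $\dim E\le2$ and the stated properties.*

1. *Let $L\subset h^2(X)$ be torsion-free of rank one. Then $h^1(E)=h^1(X)$, and $h^2(X)\to h^2(E)$ has kernel $L$ and torsion-free cokernel.*
2. *Let $\Lambda'\supset h^1(X)$ be an abelian group with $L=\Lambda'/h^1(X)$ torsion-free of rank one, and let $\rho':\Lambda'\to\operatorname{Aff}\mathcal M(X)$ extend $\rho_X$. Then $(h^1(E),\rho_E)\cong(\Lambda',\rho')$, compatibly with $h^1(X)$. If $h^2(X)$ is torsion-free, so is $h^2(E)$.*

*Proof.* Write $L=\bigcup_k\mathbb Zl_k$ with $l_k=d_kl_{k+1}$ and $d_k\ge1$.

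(1) Let $P_k$ have Euler class $l_k$. The maps $\kappa_k$ exist because circle bundles are classified by their Euler classes. Each $\kappa_k$ has degree $d_k$ on fibres, so the direct limit of the Gysin sequences is
$$0\to h^1(X)\to h^1(E)\to L\to h^2(X)\to h^2(E)\to h^1(X)\otimes L .$$
The map on $L$ is the inclusion, and the last group is torsion-free.

(2) Lift $l_k$ to $g_k\in\Lambda'$. Represent $g_k-d_kg_{k+1}\in h^1(X)$ by $f_k:M_X\to\mathbb T$. Take $P_k=M_X\times\mathbb T$ and $\kappa_k(m,z)=(m,z^{d_k}f_k(m))$.

Then $H^1(P_k)=h^1(X)\oplus\mathbb Z\zeta_k$, where $\zeta_k$ is the coordinate, and $\kappa_k^*\zeta_k=d_k\zeta_{k+1}+[f_k]$. So $\zeta_k\mapsto g_k$ identifies $h^1(E)$ with $\Lambda'$.

Prescribe $\rho_E(\zeta_1)=\rho'(g_1)$. Since $\Lambda'/(h^1(X)+\mathbb Zg_1)$ is torsion, $\rho_E=\rho'$. Finally, $H^2(P_k)=h^2(X)\oplus h^1(X)$, and direct limits preserve torsion-freeness. ∎

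**Corollary 6.4.** *Let $X$ be a finite-dimensional minimal system with $F=\operatorname{Tor}h^2(X)$ finite. Then $X$ has a neutral extension $Y$ with $\dim Y\le1$ and $h^2(Y)=F$.*

*Proof.* By Proposition 5.3 we may assume $\dim X\le1$. A finite torsion subgroup is a direct summand, so $h^2(X)=F\oplus N$ with $N$ torsion-free.

Given $e\in h^2(X)$ of infinite order, let $L\subset N$ be the pure rank-one subgroup containing its $N$-component. Apply Proposition 6.3(1) and then Proposition 5.3. Since $N/L$ is torsion-free, the resulting extension is neutral. It has dimension at most one, and $e$ becomes torsion in it.

Do this successively for the images of all elements of $h^2(X)$, and let $X'$ be the inverse limit. Repeat to obtain $X\leftarrow X'\leftarrow X''\leftarrow\cdots$. The inverse limit is the required $Y$. ∎

## 7. Proof of Theorem D

**Step 1: the rational multiples of $u$, and the simplex.** Let $\Lambda_1=\Lambda\cap\mathbb Qu$.

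If $\Lambda_1$ is not cyclic, write it as $\bigcup_k\mathbb Z\,(u/m_k)$ with $m_k\mid m_{k+1}$. Let $X_0$ be the odometer $\varprojlim\mathbb Z/m_k$.

If $\Lambda_1=\mathbb Z\,(u/m)$, take a minimal uniquely ergodic diffeomorphism of $S^3$ [FH]. Let $X_0=S^3\times\{1,\dots,m\}$ be the tower of constant height $m$ over it.

In both cases $X_0$ is minimal and uniquely ergodic. By (1), $(h^1(X_0),u_{X_0})\cong(\Lambda_1,u)$ and $h^2(X_0)=0$. Propositions 4.1 and 5.3 give a minimal system of dimension at most one with simplex $\Delta$, with $h^1=\Lambda_1$, and with $h^2$ torsion-free. The pairing on $\Lambda_1$ is forced by $\rho(u)=1$.

**Step 2: the group $\Lambda$.** Write $\Lambda$ as an increasing union of pure subgroups $\Lambda_n$, with $\Lambda_{n+1}/\Lambda_n$ of rank at most one. Apply Propositions 6.3(2) and 5.3 alternately, and pass to the inverse limit. Then apply Corollary 6.4. The result has dimension at most one, realizes $(\Delta,\Lambda,u,\rho)$, and has $h^2=0$.

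All further extensions will be tight and will preserve $h^1$.

**Step 3: the torsion of $G$.** Write $\operatorname{Tor}G=\bigcup_nF_n$, where $F_0=0$ and $F_{n+1}=F_n+\mathbb Z\gamma_n$. Suppose $\dim X\le1$ and $h^2(X)=F_n$. Let $m$ be the order of $\gamma_n$ modulo $F_n$, and put $c=m\gamma_n\in F_n$.

Lemma 5.4 with $C=\mathbb T$ changes $h^2$ to $F_n\oplus\mathbb Z\xi$. Apply Proposition 6.3(1) with $L=\mathbb Z(m\xi-c)$. The torsion subgroup of $h^2$ becomes $(F_n\oplus\mathbb Z\xi)/L\cong F_{n+1}$. Corollary 6.4 then gives dimension at most one and $h^2=F_{n+1}$. The induced map $F_n\to F_{n+1}$ is the inclusion.

The inverse limit is a system $X$ with $\dim X\le1$ and $h^2(X)=\operatorname{Tor}G$.

**Step 4: all of $G$.** Write $G/\operatorname{Tor}G$ as an increasing union of finitely generated free groups $G_n$, and choose homomorphic lifts $\lambda_n:G_n\to G$. Let $R_n$ be a wedge of circles with $H^1(R_n)=G_n$. Choose based maps $p_n:R_{n+1}\to R_n$ inducing the inclusions.

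For every nonempty open $U\subset X$, the map $H^1_c(U)\to h^2(X)$ induced by $j$ is onto. Indeed, $h^2(X)=H^1(X)_{\mathbb Z}$, and finitely many translates of $U$ cover $X$. Since $\dim X\le1$, Mayer–Vietoris shows that their groups $H^1_c$ generate $H^1(X)$.

Use a separate open subset of $U_n$ for each circle of $R_n$. Hopf's theorem then gives maps $f_n:X\to R_n$, supported in $U_n$, with
$$jf_n^*=\lambda_n-\lambda_{n+1}|_{G_n}:G_n\to\operatorname{Tor}G=h^2(X).$$
Arrange (7) and apply Lemma 5.4. We obtain $Y$ with $\dim Y\le1$. By (8),
$$t+\lambda_n(\xi)\longmapsto\pi^*t+s_n(\xi)\qquad(t\in\operatorname{Tor}G,\ \xi\in G_n)$$
is a well-defined homomorphism $G\to h^2(Y)$. It is an isomorphism by the five lemma. This finishes the proof if $S=0$.

**Step 5: the group $S$.** We construct a continuum $C_S$ with $\dim C_S\le2$, $H^1(C_S)=0$ and $H^2(C_S)=S$.

Take a countable free resolution $0\to\mathbb Z^{(I)}\to\mathbb Z^{(K)}\to S\to0$, given by $e_i\mapsto\sum_ka_{ik}e_k$. Let $E_I$ and $E_K$ be compact shrinking wedges of circles indexed by $I$ and $K$. Map the $k$th circle of $E_K$ to the possibly infinite concatenation that winds $a_{ik}$ times around the $i$th circle of $E_I$, for each $i$ in turn. For each $i$ only finitely many $a_{ik}$ are nonzero, so this defines a continuous map $E_K\to E_I$. It induces the given map on $H^1$. Let $C_S$ be its mapping cone.

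Apply Lemma 5.4 with $C=C_S$ to the system from Step 4. This preserves $h^1$ and $h^2$, and gives $h^3=S$, dimension at most two, and $(H^2)^{\mathbb Z}=0$. ∎

## 8. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* If $C(X)\rtimes\mathbb Z$ is separable and simple, then $X$ is a minimal system in our sense. So (a) and (b) are necessary, by Proposition 3.2.

Conversely, write $K_1(A)=\mathbb Z\oplus G$ and $K_0(A)=\Lambda\oplus S$ as in (a) and (b). Apply Theorem D to $(\mathcal T(A),\Lambda,[1],\rho_A|_\Lambda)$, $G$ and $S$. By Proposition 3.3, (4) and (6), the classifiable algebra $C(X)\rtimes\mathbb Z$ has the same invariant as $A$. Hence the two are isomorphic.

This gives $\dim X\le2$. If $K_0(A)$ is torsion-free, we may take $S=0$ and obtain $\dim X\le1$. Conversely, if $\dim X\le1$, then $K_0\cong h^1(X)$ is torsion-free by Proposition 3.3. The description of the zero-dimensional case is the known result for Cantor minimal systems [HPS] recalled in the introduction. ∎

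*Proof of Corollary C.* Apply Theorem D with $\Lambda=K_0(A)$, $G=K_1(A)$ and $S=0$, and break one orbit at a point. This gives a principal étale groupoid on $X$ with classifiable C\*-algebra [DPS2, Sections 2 and 3].

By [Ph, Theorem 4.1], its inclusion into $C(X)\rtimes\mathbb Z$ preserves $K_0$, the unit and the traces. It identifies $K_1$ with the kernel of a surjection $\mathbb Z\oplus K_1(A)\to\mathbb Z$. Since $\mathbb Z$ cancels from direct sums of abelian groups, this kernel is isomorphic to $K_1(A)$. Apply classification. ∎

## 9. Proof of Theorem B

Put $S=\operatorname{Tor}K_0(A)$ and $\Lambda=K_0(A)/S$, with the induced unit $u$ and pairing $\rho$. By Theorem D there is a minimal system $X$ with $\dim X\le1$ that realizes $(\mathcal T(A),\Lambda,u,\rho)$ and has $h^2(X)=K_1(A)$. We will encode the extension $0\to S\to K_0(A)\to\Lambda\to0$, together with the class of the unit, in a line bundle.

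Fix points $x_0,z_\infty\in X$ on different orbits. Recall that $J=[\frac13,\frac23]$.

**Step 1: detecting $\Lambda$ by winding numbers.** Represent each nonzero $\lambda\in\Lambda$ by a map $f_\lambda:M_X\to\mathbb T$ equal to $1$ near $\{z_\infty\}\times J$.

Every sufficiently small open neighbourhood $U$ of $z_\infty$ contains points $z$ and $T^kz$, with $k\ge1$, such that $f_\lambda$ has nonzero winding number along the orbit segment from $[z,\frac12]$ to $[T^kz,\frac12]$. Otherwise, continuing the argument of $f_\lambda$ along orbits from $U\times\{\frac12\}$ would define a continuous logarithm of $f_\lambda$. The condition on $z$ is open, so $z$ can be taken on the orbit of $x_0$.

We can therefore choose distinct points $z_n$ and $z_n'=T^{k_n}z_n$, for $n\ge0$, on the orbit of $x_0$, such that:

- both sequences converge to $z_\infty$, and $k_0=1$;
- each $f_\lambda$ has nonzero winding number along infinitely many of the corresponding segments.

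Let $Z'$ be the set of these points, and put $Z=Z'\cup\{z_\infty\}$ and $\mathcal L=H^1(M_X,Z\times J)$. The sequence of the pair gives
$$0\to\bigoplus_{z\in Z'}\mathbb Z\delta_z\to\mathcal L\to\Lambda\to0 .$$
To describe $\delta_z$, choose open neighbourhoods $O_z$ of the points $z\in Z'$. Take their closures disjoint and missing $z_\infty$, and their diameters tending to $0$. Then $\delta_z$ is the class of
$$[x,t]\mapsto\exp\big(2\pi i\,\eta_z(x)\min(1,3t,3-3t)\big), \tag{9}$$
where $\eta_z:X\to[0,1]$ is supported in $O_z$ and $\eta_z(z)=1$.

**Step 2: lifting to $K_0(A)$.** The winding numbers along the segments define a homomorphism $\omega=(\omega_n):\mathcal L\to\prod_{n\ge0}\mathbb Z$.

Suppose $[f]\in\mathcal L$ maps to $\lambda\ne0$. Then $f/f_\lambda=e^{2\pi ib}$ for a continuous real function $b$. For $z\in Z$ near $z_\infty$, the values $b[z,\frac12]$ are integers, hence eventually constant. So $f$ and $f_\lambda$ have the same winding number along all but finitely many segments, and $\omega[f]\ne0$. It follows that $\mathcal L\to\Lambda$ factors through $\omega(\mathcal L)$.

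By Specker's theorem [Sp], countable subgroups of $\prod\mathbb Z$ are free. Since $\omega_0(\tilde u)=1$, the element $\omega(\tilde u)$ belongs to a basis of $\omega(\mathcal L)$. Hence $\mathcal L\to\Lambda$ lifts to a homomorphism
$$\vartheta:\mathcal L\to K_0(A),\qquad\vartheta(\tilde u)=[1_A].$$
Put $\sigma_z=\vartheta(\delta_z)\in S$.

**Step 3: the space and the line bundle.** Apply Lemma 5.4 at $x_0$ with $C=C_S$. This gives $q:\hat X\to X$ and $\pi_1:Y_1\to X$. Because $\dim X\le1$, restriction identifies $H^2(\hat X)$ with $H^2(C_S)=S$. The map $j\,\mathrm{pr}_m^*$, which does not depend on $m$, identifies this group with $h^3(Y_1)$.

Let $\mathcal H$ be the Hopf line bundle on $S^2$. For $z=T^{-m}x_0\in Z'$, put $q_z=T^{-m}q$ and $\mathrm{pr}_z=\mathrm{pr}_m$, so that $q_z\mathrm{pr}_z=\pi_1$. The restriction $H^2_c(q_z^{-1}O_z)\to H^2(C_S)$ is onto. By Hopf's theorem there is $\varphi_z:\hat X\to S^2$, supported in $q_z^{-1}O_z$, with
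$$c_1(\varphi_z^*\mathcal H)=-\sigma_z .$$

Enumerate $Z'$. The sets $\pi_1^{-1}O_z$ converge to the unique point $y_\infty$ over $z_\infty$. Apply Lemma 5.4 to $Y_1$ at $y_\infty$, using these open sets, the constant system $R_n=S^2$, and the maps $\varphi_z\mathrm{pr}_z$. Condition (7) is arranged by homotopies of the $\varphi_z$. Call the result $Y$, and let $\pi:Y\to X$ be the composite extension. In the notation of this second blow-up, put
$$V=\mathrm{pr}_0^*g_1^*\mathcal H .$$

The extension $\pi$ is tight and preserves $h^1$ and $h^2$. Also $\dim Y\le2$ and $H^2(Y)^{\mathbb Z}=0$. In the sequence $0\to S\to h^3(Y)\to H^2(S^2)\to0$, the class $c=j(c_1(V))$ maps to a generator. For $B=B(Y,V)$, Proposition 3.3 therefore gives
$$K_1(B)\cong K_1(A),\qquad 0\to S\to K_0(B)\xrightarrow{D}\Lambda\to0 .$$

**Step 4: identifying the extension.** The space $\hat X\setminus C_S$ has dimension at most one. So the constant unit section of $\varphi_z^*\mathcal H$ outside $q_z^{-1}O_z$ extends to a unit section over $\hat X\setminus C_S$. These sections pull back and glue to a unit section of $V$ over $Y\setminus\pi^{-1}(Z)$. Pulling classes back to $Y$ and using (5), we obtain
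$$\Psi:\mathcal L\to K_0(B).$$
This map lifts $\mathcal L\to\Lambda$, and $\Psi(\tilde u)=[1_B]$.

We claim that $\Psi(\delta_z)=\sigma_z$. For the function $f$ in (9), the unitary $1+(f-1)P$ is a based loop in $t$, supported over $O_z$. It therefore defines a class in $K^0(Y)$, whose image in $K_0(B)$ is $\Psi(\delta_z)$. Over $O_z$, both $V$ and its section are pulled back from $\hat X$ through $\mathrm{pr}_z$. So this class is the pullback of a class $\xi_z\in K^0(\hat X)$ given by the same formula.

The class $\xi_z$ has rank zero, since the determinant (9) has winding number zero in $t$. Over $C_S$ the loop winds once on the summand $\mathbb C$ during $[0,\frac13]$. It is constant during $J$, and it winds once backwards on the summand $\varphi_z^*\mathcal H$ during $[\frac23,1]$. Thus
$$\xi_z|_{C_S}=[\mathbb C]-[\varphi_z^*\mathcal H],$$
so $c_1(\xi_z)=\sigma_z$. The description of the map $S\to K_0(B)$ in Proposition 3.3 proves the claim.

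Consequently $\Psi$ and $\vartheta$ agree, as maps into $S$, on the kernel of $\mathcal L\to\Lambda$. So
$$K_0(A)\to K_0(B),\qquad \sigma+\vartheta(\ell)\mapsto\sigma+\Psi(\ell)\qquad(\sigma\in S,\ \ell\in\mathcal L)$$
is a well-defined homomorphism. It induces the identity on $S$ and on $\Lambda$, so it is an isomorphism. It sends $[1_A]$ to $[1_B]$. By (4), it respects the pairing with $\mathcal T(A)\cong\mathcal M(Y)\cong\mathcal T(B)$. Since $B$ is classifiable, $A\cong B$. ∎
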